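# Nearly Optimal Monotone Circuit Lower Bounds via Hitting Rectangles

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a monotone Boolean function of $N$ variables, computable in polynomial time, that requires monotone circuits of size $2^{N/\operatorname{polylog}N}$. The best previous bounds were $2^{\tilde\Omega(\sqrt N)}$ for a function in NP and $2^{N^{1/3-o(1)}}$ for a function in P. We also show that detecting a $k$-clique in an $n$-vertex graph requires monotone size $2^{k/\operatorname{polylog}k}$ for all large $k\le n/2$. Both bounds hold for monotone real circuits. The same method gives 3-CNFs with $m$ clauses whose cutting planes refutations have length $2^{m/\operatorname{polylog}m}$. The proof adapts the hitting distributions of monochromatic rectangles of Chattopadhyay, Koucký, Loff and Mukhopadhyay.

## 1. Introduction

Every monotone function of $N$ variables has a monotone circuit of size $2^{O(N)}$, and almost all of them require size $2^{\Omega(N)}$. It has been open since the 1980s to prove a bound of the form $2^{N^{1-o(1)}}$ for an explicit function.

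### Previous results

Razborov [Raz85] proved the first superpolynomial bound. Exponential bounds followed, with exponent $N^{1/3-o(1)}$ reached by Andreev [And87] and by Harnik and Raz [HR00].

- **Functions in NP.** Cavalar, Kumar and Rossman [CKR22] proved $2^{\Omega(\sqrt N/\log N)}$. They wrote that they did not expect the approximation method with robust sunflowers to go beyond exponent $1/2$. In November 2026, [CFMSY26] still lists this exponent as the state of the art.
- **Functions in P.** The best exponent is $1/3$, due to de Rezende and Vinyals [dRV25]. Reaching $1/2$ is left open in [CFMSY26].
- **Clique on $n$ vertices.** The bound $2^{\tilde\Omega(n^{1/3})}$ of Alon and Boppana [AB87] was improved to $2^{n^{1/2-o(1)}}$ in [BM25, dRV25]. Rao's $2^{\Omega(\sqrt n)}$ bound for matching [Rao26] also transfers to clique; see [And26].

A bound of $2^{N/\operatorname{polylog}N}$ was known to follow from a conjectured lifting theorem with polylogarithmic gadgets [LMMPZ22, BK23]. We prove the bound unconditionally.

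### New results

A *monotone real circuit* of size $M$ is a sequence of functions $f_1,\dots,f_M$ on $\{0,1\}^N$, with output $f_M$. Each $f_v$ is a variable, a constant, or a gate $\varphi_v(f_u,f_{u'})$, where $u,u'<v$ and $\varphi_v:\mathbb R^2\to\mathbb R$ is nondecreasing in both arguments. Monotone Boolean circuits are the special case in which each $\varphi_v$ is $\min$ or $\max$. Logarithms are base 2.

**Theorem 1.** There is a polynomial-time computable family of monotone functions $F_N:\{0,1\}^N\to\{0,1\}$ such that, for all sufficiently large $N$, every monotone real circuit for $F_N$ has size at least $2^{N/(\log N)^{550}}$.

**Theorem 2.** For all sufficiently large $k$ and all $n\ge 2k$, every monotone real circuit deciding whether an $n$-vertex graph has a $k$-clique has size at least $2^{k/(\log k)^{365}}$.

**Theorem 3.** For infinitely many $m$ there is an unsatisfiable 3-CNF with $m$ clauses whose cutting planes refutations all have length at least $2^{m/(\log m)^{O(1)}}$.

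These bounds are optimal up to the polylogarithmic factors in the exponent (for Theorem 2, when $k\ge n^{\Omega(1)}$). We have not optimized the powers of the logarithm, and we do not obtain $2^{\Omega(N)}$.

The formulas in Theorem 3 are constructed probabilistically. To our knowledge, earlier cutting planes bounds, such as [Pud97, FPPR17, HP17, GGKS20], are at most $2^{m^c}$ with $c<1$ when measured in the number of clauses.

All three theorems follow from one general statement. Graphs may have loops and parallel edges, so each edge has one or two endpoints. For a vertex set $Z$, let $E(Z)$ be the set of edges with all their endpoints in $Z$. A graph is **$w$-sparse** if
$$|E(Z)|\le 2|Z|\qquad\text{whenever } |Z|\le w.$$
A *$q$-random* subset contains each element independently with probability $q$.

Let $G_0,G_1$ be graphs with vertex sets $V_0,V_1$, whose edges are indexed by the same set $E$. Write $E_i(Z)$ for $E(Z)$ in $G_i$. For $X\subseteq V_i$, define $x^i(X)\in\{0,1\}^E$ by
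$$x^i(X)_e=\begin{cases} i & \text{if } e\in E_i(X),\\ 1-i&\text{otherwise.}\end{cases}$$

**Theorem 4.** Let $L$ be a sufficiently large integer, $p=L^{-60}$, and $w\le 2^L$. Suppose $G_0$ and $G_1$ are $w$-sparse and each has at most $2^L$ vertices. Suppose that for each $i\in\{0,1\}$ a monotone real circuit outputs $i$ on $x^i(\mathbf X)$ with probability at least $1/2$, where $\mathbf X$ is a $p$-random subset of $V_i$. Then the circuit has size at least $2^{w/10-4}$.

### The method and its sources

Chattopadhyay, Koucký, Loff and Mukhopadhyay [CKLM17] showed that the Raz–McKenzie simulation [RM99] needs only one property of its gadget: distributions on monochromatic rectangles that hit every large rectangle. Hitting can be checked for the two players separately, and a union bound then gives one rectangle that serves both.

We use this idea for the two-party predicate "the vertex set $X$ spans an edge of the edge set $T$". For every vertex set $R$, the predicate is false on the rectangle
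$$\{X: X\cap R=\varnothing\}\ \times\ \{T: \text{every edge of } T \text{ has an endpoint in } R\}.\tag{1}$$
We choose $R$ at random. Lemma 6 establishes the hitting property that we need.

As in dag-like lifting [GGKS20], we discard a few exceptional inputs at each gate and then walk down the circuit while maintaining a rectangle. Each side of the rectangle is fixed on a small set, its *anchor*, and is rich elsewhere. Passing through a gate costs richness.

To restore richness, the players take turns replacing their side by a new one with a new anchor. Lemma 7 shows that one player can do this while respecting the other's anchor, whatever it is. The rectangles (1) then let the other player respect the new anchor.

The usual sunflower argument for a bound $2^s$ applies the spread lemma with failure probability about $2^{-s}$, and this is where the square root is lost. We apply it only with constant or inverse-polylogarithmic failure probability.

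Several other ideas are borrowed:

- The halving rounds in Lemma 6 follow the proofs of the spread lemma [ALWZ21, FKNP21, PP24].
- The maximization arguments are forms of density restoration [GLMWZ16].
- Closed sets are a form of expander closure [AR01].
- The two-stage sampling in Lemma 7 is in the spirit of mild random restrictions [LWZ20].
- Testing random cliques against random graphs follows [Ros14].
- The function in Theorem 1 is a sparse encoding of Tardos's function [Tar88].

## 2. Preliminaries

In Sections 2–5, $L$ is sufficiently large, all graphs are $w$-sparse with at most $2^L$ vertices, and
$$s=\lfloor w/5\rfloor,\qquad p=L^{-60},\qquad \theta=L^{-55}.$$
We assume $40\le w\le 2^L$, since Theorem 4 is trivial for smaller $w$. We write $\mu_p$ for the law of a $p$-random vertex set.

A random set $\mathbf Z$ is **$r$-spread** if $\Pr[Z\subseteq\mathbf Z]\le r^{|Z|}$ for every fixed set $Z$. The proof of Theorem 4 uses Hall's theorem and the following result.

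**Lemma 5 (spread lemma [FKNP21], building on [ALWZ21]).** There is an absolute constant $C_0$ with the following property. Let $\mathbf Z$ be an $r$-spread random subset of a set $\Omega$ with $|\Omega|\le2^L$. Let $a\ge1$ be an integer, and let $C_0rLa\le q\le1$. Then a $q$-random subset of $\Omega$ contains some set in the support of $\mathbf Z$ with probability at least $1-2^{-a}$.

The case $a=1$ is the fractional expectation-threshold theorem of [FKNP21]. The general case follows by taking the union of $a$ independent $(q/a)$-random sets.

Fix a graph with vertex set $V$. A set $I\subseteq V$ is **closed** if $|I|\le s$ and
$$|E(I\cup Z)\setminus E(I)|\le3|Z|\qquad\text{for all } Z\subseteq V\setminus I\text{ with }|Z|\le4s.\tag{2}$$
The empty set is closed, by sparsity.

An **anchored family** is a triple $(\mathcal F,I,S)$ in which $I$ is closed, $S\subseteq I$, and $\mathcal F$ is a family of vertex sets with $X\cap I=S$ for all $X\in\mathcal F$. Sparsity gives $|E(S)|\le2s$. A subfamily of $\mathcal F$ keeps the same anchor $(I,S)$.

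We measure richness by
$$h_q(\mathcal F)=\Pr[\exists X\in\mathcal F:\ X\setminus I\subseteq\mathbf W],$$
where $\mathbf W$ is a $q$-random subset of $V\setminus I$. This is nondecreasing in $q$.

If $h_q(\mathcal F)>0$, a **$q$-sample** $\mathbf X$ from $\mathcal F$ is obtained as follows. Draw $\mathbf W$ conditioned on the event above, and take the first $X\in\mathcal F$, in a fixed order, with $X\setminus I\subseteq\mathbf W$. Directly from the definition,
$$\Pr[Z\subseteq\mathbf X]\le q^{|Z|}/h_q(\mathcal F)\qquad\text{for } Z\subseteq V\setminus I,\tag{3}$$
$$h_q(\mathcal F')\ge\Pr[\mathbf X\in\mathcal F']\cdot h_q(\mathcal F)\qquad\text{for }\mathcal F'\subseteq\mathcal F.\tag{4}$$

## 3. The hitting lemma

A vertex set *covers* an edge set $T$ if it contains an endpoint of every edge of $T$.

**Lemma 6.** Let $I$ be closed. Let $\mathbf T$ be an $L^{-18}$-spread random subset of $E\setminus E(I)$ that always has at most $2s$ edges. With probability at least $1-1/L$, a $\frac12$-random subset of $V\setminus I$ covers some set in the support of $\mathbf T$.

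The endpoints of $\mathbf T$ need not be spread, so Lemma 5 does not apply directly.

*Proof.* Put
$$q=\frac1{2L},\qquad\delta=L^{-2},\qquad\kappa=L^3,\qquad\ell_t=2s\cdot2^{-t}.$$
For an edge set $T$, let $V(T)$ be the set of its endpoints outside $I$.

Let $\mathcal T_0$ be the support of $\mathbf T$. For $0\le t<L$, let $\mathcal T_{t+1}$ consist of all $K\subseteq E\setminus E(I)$ such that $|K|\le\ell_{t+1}$ and
$$\Pr[\exists T\in\mathcal T_t:\ \mathbf R\text{ covers }T\setminus K]\ge1-\delta,\tag{5}$$
where $\mathbf R$ is a $q$-random subset of $V\setminus I$. Members of $\mathcal T_t$ have size at most $\ell_t$.

**Claim.** Let $\mathcal E$ be the event that $\mathbf T$ contains a member of $\mathcal T_t$ but no member of $\mathcal T_{t+1}$. Then $\Pr[\mathcal E]<\delta$.

Suppose instead that $\Pr[\mathcal E]\ge\delta$. On $\mathcal E$, let $\mathbf T'$ be the first member of $\mathcal T_t$ contained in $\mathbf T$. Choose an edge set $K$ and a vertex set $Z$ maximizing
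$$\kappa^{|K|+|Z|}\,\Pr[\mathcal E,\ K\subseteq\mathbf T',\ Z\subseteq V(\mathbf T')].$$
Let $\mathcal E^*$ be the event inside this probability. The maximum is at least $\delta$, as $K=Z=\varnothing$ shows, so $\mathcal E^*$ has positive probability. In particular, $K\cap E(I)=\varnothing$, $Z\cap I=\varnothing$, and $|Z|\le2\ell_t\le4s$.

We show that $K\in\mathcal T_{t+1}$. This is a contradiction, because on $\mathcal E^*$ the set $\mathbf T$ contains $K$ and contains no member of $\mathcal T_{t+1}$.

*The size of $K$.* Since $\mathbf T$ is spread,
$$\delta\le\kappa^{|K|+2\ell_t}L^{-18|K|}.$$
If $|K|>\ell_t/2$, then $|K|\ge1$ and the right side is at most $(\kappa^5L^{-18})^{|K|}\le L^{-3}<\delta$. Hence $|K|\le\ell_{t+1}$.

*Condition (5).* By maximality, for every edge set $K'$ disjoint from $K$ and every vertex set $Z'$ disjoint from $Z$,
$$\Pr[K'\subseteq\mathbf T',\ Z'\subseteq V(\mathbf T')\mid\mathcal E^*]\le\kappa^{-|K'|-|Z'|}.\tag{6}$$

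Let $F=E(I\cup Z)\setminus E(I)$. Every $F'\subseteq F$ is contained in $E(I\cup V(F'))\setminus E(I)$, and $V(F')\subseteq Z$. So (2) gives $|F'|\le3|V(F')|$. By Hall's theorem there is a map $\phi:F\to Z$ that sends each edge to one of its endpoints and is at most three-to-one.

Condition on $\mathcal E^*$ and define
$$\mathbf C=(V(\mathbf T')\setminus Z)\ \cup\ \phi\big((\mathbf T'\setminus K)\cap F\big).$$
The set $\mathbf C\subseteq V\setminus I$ covers $\mathbf T'\setminus K$. Indeed, an edge in $F$ is covered by its image under $\phi$, and any other edge of $\mathbf T'$ has an endpoint outside $I\cup Z$.

Suppose a fixed set $U$ is contained in $\mathbf C$. Then $U\setminus Z\subseteq V(\mathbf T')$, and for each $z\in U\cap Z$ the set $\mathbf T'$ contains an edge of $\phi^{-1}(z)\setminus K$. These edges are distinct, and there are at most $3^{|U|}$ ways to choose them. By (6),
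$$\Pr[U\subseteq\mathbf C\mid\mathcal E^*]\le(3/\kappa)^{|U|}.$$

Apply Lemma 5 to $\mathbf C$ with $r=3L^{-3}$ and $a=\lceil2\log L\rceil$. For large $L$ we have $C_0rLa\le q$. So with probability at least $1-\delta$, the set $\mathbf R$ contains a possible value of $\mathbf C$. This proves (5), and hence the claim.

By the claim, $\mathbf T$ contains a member of $\mathcal T_L$ with probability at least $1-L\delta>0$. Since $\ell_L<1$, it follows that $\varnothing\in\mathcal T_L$.

Set $T_L=\varnothing$, and expose independent $q$-random sets $\mathbf R_{L-1},\dots,\mathbf R_0$ in this order. Given $T_{t+1}\in\mathcal T_{t+1}$, condition (5) shows that with probability at least $1-\delta$ we can choose $T_t\in\mathcal T_t$ such that $\mathbf R_t$ covers $T_t\setminus T_{t+1}$.

All $L$ steps succeed with probability at least $1-1/L$. In that case $\bigcup_t\mathbf R_t$ covers $T_0$, because $T_0\subseteq\bigcup_t(T_t\setminus T_{t+1})$. Finally, $\bigcup_t\mathbf R_t$ is a $q'$-random set with $q'\le Lq=1/2$. ∎

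## 4. Almost every set can be given a new anchor

Let $\mathcal A$ be a family of vertex sets, and let $c:\mathcal A\to\mathbb R$. Call $X\in\mathcal A$ **good for $(\mathcal A,c)$** if, for every $J\subseteq V\setminus X$ with $|J|\le2s$, there is an anchored family $(\mathcal F,I,S)$ such that

1. $X\in\mathcal F\subseteq\mathcal A$;
2. every $X'\in\mathcal F$ satisfies $X'\cap J=\varnothing$ and $c(X')\ge c(X)$;
3. $h_\theta(\mathcal F)\ge1/2$.

**Lemma 7.** For every $\mathcal A$ and $c$, the members of $\mathcal A$ that are not good have $\mu_p$-measure less than $2^{1-s/2}$.

There are too many sets $J$ for a union bound. We instead place $X$ inside a sparse random set $W$, where only the small set $J\cap W$ matters.

*Proof.* Let $\mathcal B$ be the family of members that are not good. For each $X\in\mathcal B$, fix a set $J(X)$ for which the definition fails. Suppose $\mu_p(\mathcal B)\ge2^{1-s/2}$.

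**Step 1: a large subfamily whose members avoid each other's sets $J(X)$.**

Put $\sigma=L^{-2}$. Let $\mathbf W$ be a $\sigma$-random subset of $V$, and let $\mathbf X$ be a $(p/\sigma)$-random subset of $\mathbf W$. Then $\mathbf X$ is $p$-random.

Given $\mathbf X$, a vertex outside $\mathbf X$ lies in $\mathbf W$ with probability $(\sigma-p)/(1-p)\le\sigma$. Markov's inequality therefore gives
$$\Pr\big[\mathbf X\in\mathcal B,\ |J(\mathbf X)\cap\mathbf W|\le4\sigma s\big]\ge\tfrac12\mu_p(\mathcal B)\ge2^{-s/2}.$$
The number of vertex sets of size at most $4\sigma s$ is at most
$$(2^L+1)^{4\sigma s}\le2^{8s/L}\le2^{s/2}.$$
Hence there are fixed sets $W$ and $Q$ such that the family
$$\mathcal G=\{X\in\mathcal B:\ X\subseteq W,\ J(X)\cap W=Q\}$$
satisfies $\nu(\mathcal G)\ge2^{-s}$, where $\nu$ is the law of a $(p/\sigma)$-random subset of $W$. For all $X,X'\in\mathcal G$,
$$X'\cap J(X)=X'\cap Q=X'\cap J(X')=\varnothing.\tag{7}$$

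**Step 2: choosing the anchor.**

From now on $\mathbf X\sim\nu$. For $I\subseteq V$ and $S\subseteq I\cap W$, put
$$\rho(I,S)=\Pr[\mathbf X\in\mathcal G\mid\mathbf X\cap I=S].$$
Among such pairs with $|I|\le5s$, choose one maximizing
$$\rho(I,S)\,2^{|E(I)|-3|I|}.$$
The maximum is at least $\rho(\varnothing,\varnothing)\ge2^{-s}$. Sparsity gives $|E(I)|-3|I|\le-|I|$. Therefore
$$|I|\le s\qquad\text{and}\qquad\rho(I,S)\ge2^{-s}.$$

Let $Z\subseteq V\setminus I$ with $|Z|\le4s$. By maximality, for every $S'\subseteq Z\cap W$,
$$\rho(I\cup Z,S\cup S')\le\rho(I,S)\,2^{3|Z|-|E(I\cup Z)\setminus E(I)|}.\tag{8}$$
The positive number $\rho(I,S)$ is a weighted average of the left sides of (8) over $S'$. So the exponent in (8) is nonnegative. This proves that $I$ is closed.

Next, for every $Z\subseteq W\setminus I$,
$$\rho(I\cup Z,S\cup Z)\le8^{|Z|}\rho(I,S).$$
For $|Z|\le4s$ this follows from (8). For larger $Z$, the right side exceeds 1.

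Let $\mathcal F=\{X\in\mathcal G:X\cap I=S\}$. By Bayes' rule, for $Z\subseteq W\setminus I$,
$$\Pr[Z\subseteq\mathbf X\mid\mathbf X\in\mathcal F]=(p/\sigma)^{|Z|}\,\frac{\rho(I\cup Z,S\cup Z)}{\rho(I,S)}\le(8L^{-58})^{|Z|}.$$
For $Z\not\subseteq W$ the probability is zero. Thus $\mathbf X\setminus I$, conditioned on $\mathbf X\in\mathcal F$, is $8L^{-58}$-spread. Since $8C_0L^{-57}\le\theta$, Lemma 5 gives $h_\theta(\mathcal F)\ge1/2$.

**Step 3: the contradiction.**

Choose $X\in\mathcal F$ minimizing $c$. By (7), the anchored family $(\mathcal F,I,S)$ satisfies conditions 1–3 for $X$ and $J(X)$. This contradicts the choice of $J(X)$. ∎

## 5. Proof of Theorem 4

Suppose a circuit $f_1,\dots,f_M$ satisfies the hypothesis and has $M\le2^{s/2-3}$. We derive a contradiction. This suffices, because $s/2-3\ge w/10-4$.

For each node $v$, define
$$c^1_v(X)=f_v(x^1(X))\quad(X\subseteq V_1),\qquad c^0_v(X)=-f_v(x^0(X))\quad(X\subseteq V_0).$$

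Let $\mathcal A^i_0$ be the family of all $X\subseteq V_i$ such that the circuit outputs $i$ on $x^i(X)$. For $v=1,\dots,M$, let $\mathcal A^i_v$ consist of the members of $\mathcal A^i_{v-1}$ that are good for $(\mathcal A^i_{v-1},c^i_v)$ in the graph $G_i$. These families decrease with $v$. By Lemma 7,
$$\mu_p(\mathcal A^i_M)\ge\tfrac12-M\,2^{1-s/2}\ge\tfrac14.\tag{9}$$

A **position at $v$** is a pair of anchored families, $(\mathcal F_i,I_i,S_i)$ in $G_i$ for $i=0,1$, with two properties.

- **Separation:** $c^0_v(X_0)+c^1_v(X_1)>0$ for all $X_0\in\mathcal F_0$ and $X_1\in\mathcal F_1$.
- **Compatibility:** $E_i(X)\cap E_{1-i}(S_{1-i})=\varnothing$ for both $i$ and all $X\in\mathcal F_i$.

The position has **level $t$** if $\mathcal F_i\subseteq\mathcal A^i_t$ for both $i$. It is **$(\alpha,\beta)$-rich** if, for some $i$,
$$h_\theta(\mathcal F_i)\ge\alpha\qquad\text{and}\qquad h_{2\theta}(\mathcal F_{1-i})\ge\beta.$$

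The next lemma improves both richness parameters by a factor of 4. In doing so, it exchanges the roles of the two sides.

**Lemma 8 (restoring richness).** If there is a $(\frac18,\frac1{64})$-rich position at $v$ of level $v$, then there is a $(\frac12,\frac1{16})$-rich position at $v$ of level $v-1$.

*Proof.* Let $\{i,j\}=\{0,1\}$, with $h_\theta(\mathcal F_i)\ge1/8$ and $h_{2\theta}(\mathcal F_j)\ge1/64$.

**Candidates for the new side $j$.** Let $X\in\mathcal F_j$. By compatibility, each of the at most $2s$ edges in $E_i(S_i)$ has a $G_j$-endpoint outside $X$. Choose one such endpoint for each edge, forming a set $J$.

Since $X\in\mathcal A^j_v$, it is good for $(\mathcal A^j_{v-1},c^j_v)$. So there is an anchored family $(\mathcal F^X,I^X,S^X)$ in $G_j$ with
$$X\in\mathcal F^X\subseteq\mathcal A^j_{v-1},\qquad h_\theta(\mathcal F^X)\ge\tfrac12,$$
such that every $X'\in\mathcal F^X$ satisfies
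$$E_j(X')\cap E_i(S_i)=\varnothing\qquad\text{and}\qquad c^j_v(X')\ge c^j_v(X).\tag{10}$$
Note that $S^X\subseteq X$. Define
$$T(X)=E_j(S^X)\setminus\big(E_j(S_j)\cup E_i(I_i)\big).$$
This set has at most $2s$ edges.

**The sets $T(X)$ are spread.** Let $\mathbf X$ be a $2\theta$-sample from $\mathcal F_j$. Let $F$ be a nonempty edge set contained in $T(X)$ for some $X\in\mathcal F_j$. Let $Z$ be the set of $G_j$-endpoints of $F$ outside $I_j$. Then $Z\subseteq S^X$, so $|Z|\le s$.

No edge of $F$ lies in $E_j(I_j)$, because such an edge would lie in $E_j(X\cap I_j)=E_j(S_j)$. Thus $F\subseteq E_j(I_j\cup Z)\setminus E_j(I_j)$, and (2) gives $|Z|\ge|F|/3$.

The set $Z$ depends only on $F$, and $F\subseteq T(\mathbf X)$ implies $Z\subseteq\mathbf X$. By (3),
$$\Pr[F\subseteq T(\mathbf X)]\le64(2\theta)^{|F|/3}\le\big(64(2\theta)^{1/3}\big)^{|F|}\le L^{-18|F|}.$$
The last step holds for large $L$ because $55/3>18$.

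**One rectangle serves both sides.** Let $\mathbf R$ be a $\frac12$-random subset of $V_i\setminus I_i$. Apply Lemma 6 in $G_i$ with the closed set $I_i$. With probability at least $1-1/L$, the set $\mathbf R$ covers $T(X)$ in $G_i$ for some $X\in\mathcal F_j$.

For the other side, put $\mathcal F_i^R=\{Y\in\mathcal F_i:Y\cap R=\varnothing\}$. If $\mathbf W$ is an independent $2\theta$-random subset of $V_i\setminus I_i$, then $\mathbf W\setminus\mathbf R$ is $\theta$-random. Hence
$$\mathbb E\big[h_{2\theta}(\mathcal F_i^{\mathbf R})\big]=h_\theta(\mathcal F_i)\ge\tfrac18.$$
It follows that $h_{2\theta}(\mathcal F_i^{\mathbf R})\ge1/16$ with probability at least $1/16$.

Since $1/16>1/L$, we can fix $R$ and $X\in\mathcal F_j$ such that $R$ covers $T(X)$ in $G_i$ and $h_{2\theta}(\mathcal F_i^R)\ge1/16$.

**The new position.** Take $(\mathcal F_i^R,I_i,S_i)$ and $(\mathcal F^X,I^X,S^X)$. This pair has level $v-1$ and is $(\frac12,\frac1{16})$-rich. Separation follows from the old separation and (10). Compatibility for members of $\mathcal F^X$ is also given by (10).

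It remains to show that $E_i(Y)\cap E_j(S^X)=\varnothing$ for every $Y\in\mathcal F_i^R$. An edge $e$ in this intersection would fall under one of three cases.

- If $e\in E_j(S_j)$, the old compatibility of $Y$ fails.
- If $e\in E_i(I_i)$, then $e\in E_i(Y\cap I_i)=E_i(S_i)$. Also $e\in E_j(X)$, so the old compatibility of $X$ fails.
- Otherwise $e\in T(X)$, so $e$ has a $G_i$-endpoint in $R$. This is impossible, since $e\in E_i(Y)$ and $Y\cap R=\varnothing$. ∎

**Lemma 9 (passing through a gate).** Suppose $f_v=\varphi_v(f_u,f_{u'})$, and there is a $(\frac12,\frac1{16})$-rich position at $v$ of level $v-1$. Then for some $t\in\{u,u'\}$ there is a $(\frac18,\frac1{64})$-rich position at $t$ of level $t$.

*Proof.* Let $i$ witness the richness. Let $\mathbf X_i$ be a $\theta$-sample from $\mathcal F_i$, and let $\mathbf X_{1-i}$ be an independent $2\theta$-sample from $\mathcal F_{1-i}$.

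Separation says that $f_v(x^1(\mathbf X_1))>f_v(x^0(\mathbf X_0))$ always. Since $\varphi_v$ is nondecreasing, every outcome satisfies the same strict inequality at $u$ or at $u'$. So for some $t\in\{u,u'\}$, the variables
$$\mathbf a=f_t(x^1(\mathbf X_1)),\qquad\mathbf b=f_t(x^0(\mathbf X_0))$$
satisfy $\Pr[\mathbf a>\mathbf b]\ge1/2$.

Let $\lambda$ be the largest value of $\mathbf a$ with $\Pr[\mathbf a\ge\lambda]\ge1/4$. Then $\Pr[\mathbf a>\lambda]<1/4$. The event $\mathbf a>\mathbf b$ implies $\mathbf a>\lambda$ or $\mathbf b<\lambda$, so $\Pr[\mathbf b<\lambda]\ge1/4$.

Keep the anchors and pass to the subfamilies
$$\{X\in\mathcal F_1:f_t(x^1(X))\ge\lambda\},\qquad\{X\in\mathcal F_0:f_t(x^0(X))<\lambda\}.$$
They are separated at $t$ and remain compatible. By (4), they are $(\frac18,\frac1{64})$-rich. They have level $t$, because $t\le v-1$ and the families $\mathcal A^0_v,\mathcal A^1_v$ decrease with $v$. ∎

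**Completing the proof.** Take $\mathcal F_i=\mathcal A^i_M$ with $I_i=S_i=\varnothing$. This is a position at the output node $M$, of level $M$. By (9), both sides satisfy $h_\theta(\mathcal F_i)\ge\mu_p(\mathcal F_i)\ge1/4$.

Apply Lemmas 8 and 9 alternately. The node index decreases, so we reach a $(\frac18,\frac1{64})$-rich position at a node that is a constant or a variable. Both families are nonempty, so separation rules out a constant.

Suppose the node is the variable indexed by $e$. Separation forces $e\in E_i(X)$ for both $i$ and all $X\in\mathcal F_i$. Compatibility for a member of $\mathcal F_1$ then gives $e\notin E_0(S_0)$.

Hence $e$ has a $G_0$-endpoint $z\notin S_0$. Every $X\in\mathcal F_0$ contains $z$, and $X\cap I_0=S_0$, so $z\notin I_0$. It follows that
$$h_\theta(\mathcal F_0)\le h_{2\theta}(\mathcal F_0)\le2\theta<\tfrac1{64}.$$
This contradicts richness and proves Theorem 4. ∎

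## 6. Applications

We need a standard estimate.

**Lemma 10.** Let $D\ge1$. Consider a random graph on $n$ vertices in which, for every vertex set $Z$, the number $|E(Z)|$ is binomial with mean at most $D|Z|^2/n$. With probability at least $0.9$, the graph is $\lfloor n/(100D^2)\rfloor$-sparse.

*Proof.* Let $1\le z\le n/(100D^2)$. The probability that some set of $z$ vertices spans at least $2z$ edges is at most
$$\Big(\frac{en}{z}\Big)^z\Big(\frac{eDz}{2n}\Big)^{2z}=\Big(\frac{e^3D^2z}{4n}\Big)^z\le0.06^z.$$
The sum over $z\ge1$ is less than $0.1$. ∎

### 6.1 Clique

For a simple graph $H$ on $[n]$, define
$$\bar\vartheta(H)=\min\{\lambda_{\max}(B):\ B\text{ real symmetric},\ B_{uv}=1\text{ whenever }u=v\text{ or }uv\in H\}.$$
This is the Lovász number of the complement of $H$ [Lov79]. Adding an edge adds a constraint, so $\bar\vartheta$ is nondecreasing. A $k$-clique gives an all-ones principal submatrix of order $k$, and so forces $\bar\vartheta(H)\ge k$.

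For a given $n$, set
$$L=\lceil2\log n\rceil,\qquad p=L^{-60},\qquad D=L^{182},\qquad k_n=\lceil pn/2\rceil.$$
For a simple graph $G=([n],E)$ and $x\in\{0,1\}^E$, let $H_G(x)$ be the complete graph on $[n]$ with the edges $\{e\in E:x_e=0\}$ deleted.

**Proposition 11.** For all sufficiently large $n$, there is a simple graph $G=([n],E)$ with $|E|\le nD$ and the following property. Suppose a monotone real circuit on $\{0,1\}^E$ outputs 1 whenever $H_G(x)$ has a $k_n$-clique, and outputs 0 whenever $\bar\vartheta(H_G(x))<k_n-2$. Then its size is at least $2^{n/(\log n)^{365}}$.

*Proof.* Draw $G$ from $G(n,D/n)$, and let $\mathbf Y$ be a $p$-random subset of its edges. Unconditionally, $\mathbf Y$ has law $G(n,d/n)$, where $d=pD=L^{122}$. Let $A$ be its adjacency matrix.

We use the matrix Bernstein inequality [Tro12]. For independent, mean-zero, symmetric $n\times n$ matrices $Z_a$ with $\|Z_a\|\le1$ and $\|\sum_a\mathbb EZ_a^2\|\le d$, it states that
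$$\Pr\Big[\Big\|\sum_aZ_a\Big\|\ge t\Big]\le2n\exp\Big(-\frac{t^2}{2d+2t/3}\Big).$$
Apply it to $A-\mathbb EA$, with one summand per vertex pair and $t=3\sqrt{d\ln n}\le3d$. We get $\|A-\mathbb EA\|\le3\sqrt{d\ln n}$ with probability $1-o(1)$.

The matrix
$$B=\mathbf 1\mathbf 1^{\mathsf T}-\frac ndA=\mathrm{Id}-\frac nd(A-\mathbb EA)$$
is feasible in the definition of $\bar\vartheta(\overline{\mathbf Y})$, where $\overline{\mathbf Y}$ is the complement graph on $[n]$. So with probability $1-o(1)$,
$$\bar\vartheta(\overline{\mathbf Y})\le1+3n\sqrt{(\ln n)/d}\le1+3pn/\sqrt L<k_n-2.\tag{11}$$

By Chernoff's bound, Lemma 10 and Markov's inequality, we can fix $G$ such that:

- $|E|\le nD$;
- $G$ is $w$-sparse for $w=\lfloor n/(100D^2)\rfloor$;
- (11) holds with probability at least $1/2$ over $\mathbf Y$.

Let $G_1=G$. Let $G_0$ have vertex set $E$, with the edge indexed by $e$ being a loop at the vertex $e$. Then $E_0(Z)=Z$, so $G_0$ is $w$-sparse. Both graphs have at most $n^2\le2^L$ vertices.

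Every $X\subseteq[n]$ is a clique in $H_G(x^1(X))$, and a $p$-random $X$ has at least $k_n$ elements with probability $1-o(1)$. Also $H_G(x^0(\mathbf Y))=\overline{\mathbf Y}$. So Theorem 4 applies. It gives size at least $2^{w/10-4}=2^{\Omega(n/(\log n)^{364})}$. ∎

**Proof of Theorem 2.** A circuit for $k_n$-clique on $n$ vertices, with the non-edges of $G$ fixed to 1, satisfies the hypothesis of Proposition 11. So it has size at least $2^{n/(\log n)^{365}}$.

Now take a circuit for $k$-clique on at least $2k$ vertices, and let $k'$ be the value of $k_n$ at $n=k$. Leave the edges among the first $k$ vertices free. Make the next $k-k'$ vertices adjacent to each other and to the first $k$. Isolate all remaining vertices. The restricted circuit decides $k'$-clique on $k$ vertices, so it has size at least $2^{k/(\log k)^{365}}$. ∎

### 6.2 A hard function in P

**Proof of Theorem 1.** We first recall Tardos's construction [Tar88]. By [GLS81], there is a deterministic polynomial-time algorithm computing a rational number $\tilde\vartheta(H)$ within $n^{-2}$ of $\bar\vartheta(H)$. Let $|H|$ be the number of edges of $H$, and put
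$$\tau(H)=\tilde\vartheta(H)+2n^{-2}|H|.$$
Adding an edge lowers the first term by at most $2n^{-2}$ and raises the second by exactly $2n^{-2}$. So $\tau$ is nondecreasing. Also $|\tau-\bar\vartheta|\le1$.

Define $\mathrm{Tar}_n(H)=1$ if $\tau(H)\ge k_n-1$, and $\mathrm{Tar}_n(H)=0$ otherwise. This function is monotone and computable in polynomial time. It accepts graphs with a $k_n$-clique and rejects graphs with $\bar\vartheta<k_n-2$.

The graph $G$ of Proposition 11 is not explicit, so we make its description part of the input. Given $N$, let $n\ge2$ be the largest integer with
$$nD\,(4\lceil\log n\rceil+1)\le N,$$
where $D$ depends on $n$ as above. If there is no such $n$, set $F_N=0$. For large $N$ we have $n=\Omega(N/(\log N)^{183})$.

Divide the input into $nD$ slots, ignoring leftover bits. Each slot has one *value bit* and $2\lceil\log n\rceil$ *address pairs* of bits. The pairs 01 and 10 encode the bits 0 and 1, so the address pairs of a slot can name two vertices. Define $F_N$ as follows.

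1. If some address pair is 00, output 0.
2. Otherwise, if some address pair is 11, output 1.
3. Otherwise, start from the complete graph on $[n]$. For each slot that names two distinct vertices of $[n]$ and has value bit 0, delete the edge between them. Output $\mathrm{Tar}_n$ of the resulting graph.

This takes polynomial time. To check monotonicity, let $y\le y'$ and $F_N(y)=1$. Neither input has a pair 00. If $y'$ has a pair 11, it is accepted. Otherwise $y$ and $y'$ have the same addresses, so the graph of $y'$ contains the graph of $y$, and again $y'$ is accepted.

Finally, fix the addresses of $|E|$ slots to list the edges of $G$. In the other slots, fix every address pair to 01 and the value bit to 1. The restricted function is $x\mapsto\mathrm{Tar}_n(H_G(x))$. By Proposition 11, for large $N$ it requires size at least
$$2^{n/(\log n)^{365}}\ge2^{N/(\log N)^{550}}.\qquad∎$$

### 6.3 Cutting planes

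We use Pudlák's interpolation theorem [Pud97] in the following form. Let $\Phi_1(x,y^1)$ and $\Phi_0(x,y^0)$ be CNFs that share only the variables $x$, with these variables occurring only positively in $\Phi_1$. Suppose $\Phi_0\wedge\Phi_1$ has a cutting planes refutation of length $\ell$. Then there is a monotone real circuit, of size polynomial in $\ell$ and the size of the formula, that outputs $i$ on every $x$ for which $\Phi_i(x,\cdot)$ is satisfiable.

**Proof of Theorem 3.** For large $L$, put
$$p=L^{-60},\qquad b=L^{61},\qquad n=b\lfloor2^L/b\rfloor,\qquad D=2b^4,\qquad E=[nD].$$
Define graphs $G_0,G_1$ on $[n]$ by giving each $e\in E$ independent uniform endpoints $u_i(e),v_i(e)$ in $G_i$. Partition $[n]$ into blocks of size $b$.

The formula $\Phi_i$ contains the clause $\bigvee_{u\in P}y^i_u$ for every block $P$. In addition, for each $e\in E$,
$$\Phi_1\text{ contains }\ \neg y^1_{u_1(e)}\vee\neg y^1_{v_1(e)}\vee x_e,\qquad\Phi_0\text{ contains }\ \neg y^0_{u_0(e)}\vee\neg y^0_{v_0(e)}\vee\neg x_e.$$
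Split the block clauses into clauses of width at most 3 in the usual way, using fresh variables private to each side. The resulting formula has $m=\Theta(nD)$ clauses.

A satisfying assignment would give sets $Y_0,Y_1\subseteq[n]$, each of size at least $n/b$, with $E_0(Y_0)\cap E_1(Y_1)=\varnothing$. The probability that such sets exist is at most
$$4^n(1-b^{-4})^{nD}\le(4/e^2)^n=o(1).$$
By this estimate and Lemma 10, we can fix the graphs so that the formula is unsatisfiable and both graphs are $w$-sparse, where
$$w=\lfloor n/(100D^2)\rfloor=m/(\log m)^{O(1)}.$$

A $p$-random set $X\subseteq[n]$ meets every block with probability at least $1-2^Le^{-pb}=1-o(1)$. When it does, $\Phi_i(x^i(X),\cdot)$ is satisfiable: let $y^i$ be the indicator of $X$ and set the fresh variables accordingly.

So the interpolating circuit satisfies the hypothesis of Theorem 4 and has size at least $2^{w/10-4}$. Hence $\ell\ge2^{m/(\log m)^{O(1)}}$. ∎
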